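# Beyond Behrend in the Brown–Erdős–Sós problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** The best constructions for the (7,4)-problem of Brown, Erdős and Sós have been of Behrend type since 1978. We construct (7,4)-free triple systems with $n^2\exp(-(\log n)^{2/5+o(1)})$ triples. We also construct linear triple systems of positive density in which the links of any two points form a union of paths of bounded length. The (7,4)-conjecture is equivalent to the statement that the bound on the length cannot be 3. Finally, we construct graphs with $n^2/(\log n)^{O(1)}$ edges, properly coloured with $n$ colours, in which every 4-cycle is rainbow.

## 1. Introduction

A *$(v,k)$-configuration* is a set of $k$ triples spanning at most $v$ points. Let $f(n;v,k)$ be the largest number of triples on $n$ points containing no such configuration. Kwan, Sah, Sawhney and Simkin [15] proved that there are Steiner triple systems with no small $(k+2,k)$-configurations.

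With one more point this is impossible, for a simple reason. A triple system $\mathcal H$ is *linear* if any two points lie in at most one triple. For points $p\ne q$, let $\mathcal H_{pq}$ be the graph of pairs $ab$, disjoint from $\{p,q\}$, such that $pab$ or $qab$ is a triple. In a linear system its components are paths and even cycles. In a Steiner triple system it is a union of cycles on $n-3$ points. It therefore has $k$ edges on at most $k+1$ points, and these give a $(k+3,k)$-configuration.

The Brown–Erdős–Sós conjecture [3], highlighted in [15], asserts that $(k+3,k)$-configurations remain unavoidable at every positive density: $f(n;k+3,k)=o(n^2)$.

### Previous results

Ruzsa and Szemerédi [17] proved the case $k=3$. Every case $k\ge4$ is open. See [6] for an approximate version and [11, 18] for linear systems of high density.

The construction in [17], based on Behrend's sets [2], gives
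$$f(n;7,4)\ge n^2\exp\big(-O(\sqrt{\log n})\big).$$
Refinements of Behrend's construction, most recently [7, 8], have not changed the exponent $1/2$. Kong, Shangguan and Wang [14] recently obtained $f(n;k+3,k)\ge n^{2-o(1)}$ for all $k\le11$. At positive density, Gishboliner and Shapira [10] showed how to avoid one particular (9,6)-configuration, the $3\times3$ grid.

### New results

**Theorem 1.** For an absolute constant $C$ and all large $n$,
$$f(n;7,4)\ \ge\ n^2\exp\big(-C(\log n)^{2/5}(\log\log n)^{4/5}\big).$$

Next, the configurations supplied by the graphs $\mathcal H_{pq}$ can be avoided altogether at positive density once $k$ is large.

**Theorem 2.** There are absolute constants $c>0$ and $L$ with the following property. For all large $n$ there is a linear triple system $\mathcal H$ with $n$ points and at least $cn^2$ triples in which every $\mathcal H_{pq}$ is a disjoint union of paths with at most $L$ edges each.

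The (7,4)-conjecture is equivalent to the failure of this statement for $L=3$. This follows from Lemma 5 below and the usual passage to a linear tripartite subsystem; see also [13].

Rankin's sets [16] give density $\exp(-(\log n)^\gamma)$ in Theorem 2, with $\gamma\to0$ as $L\to\infty$. We know of no better earlier bound. By the multidimensional Szemerédi theorem, no dense subset of the addition table of $\mathbb Z_N$ has the stated property.

Burr, Erdős, Graham and Sós [4] asked whether a graph with $n$ vertices and $cn^2$ edges can be coloured with $n$ colours so that every 4-cycle is rainbow. This amounts to forbidding one of the three orientations of the tripartite (7,4)-configuration. The best earlier construction known to us is again of Behrend type. We come within a polylogarithmic factor of positive density.

**Theorem 3.** For all large $n$ there is a graph with $n$ vertices and at least $n^2/(\log n)^{33}$ edges that has a proper edge-colouring with $n$ colours in which every 4-cycle is rainbow.

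Our method also shows that supersaturation, which holds for (6,3) by the triangle removal lemma, fails for (7,4).

**Proposition 4.** For infinitely many $n$ there is a linear triple system with $n$ points, $n^2/72$ triples and only $O(n^3/\log n)$ $(7,4)$-configurations.

We do not settle the Brown–Erdős–Sós conjecture. The constant $L$ is very large, and Theorem 2 does not exclude $(k+3,k)$-configurations of other shapes.

### Method and sources

We replace the equation $x+y+z=0$ by $x+y+z=\phi$, where $\phi$ depends on the triple. In a (7,4)-configuration, two of the triples can then detect information stored in $\phi$ by the other two.

A different perturbation of the group law is used in [14] to exclude grids. We also use Behrend's spheres, Rankin's iteration of them, and first-difference labels in the style of Cole and Vishkin [5]. Lemma 7 rests on the standard sampling bound for approximate rank (see [1]). Proposition 4 resembles the shifted matchings of [9], and Theorem 3 is in the spirit of geometric constructions such as [12].

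## 2. Perturbed addition tables

Write $\mathbb T=\mathbb R/\mathbb Z$. Let $\|t\|$ be the distance from $t$ to $\mathbb Z$, let $\{t\}$ be the fractional part, and let $|\cdot|$ be the Euclidean norm. Fix $\varepsilon=10^{-4}$.

Let $G$ be a finite abelian group of order prime to 3, and put
$$\Omega=\{(w^1,w^2,w^3)\in G^3: w^1+w^2+w^3=0\}.$$
Given $E\subseteq\Omega$ and $\phi:E\to G$, identify $e=(w^1,w^2,w^3)\in E$ with the unique $(x,y,z)\in G^3$ satisfying
$$y-z=w^1,\qquad z-x=w^2,\qquad x-y=w^3,\qquad x+y+z=\phi(e).$$
This gives a tripartite triple system with $|E|$ edges on three copies of $G$. Superscripts are read modulo 3.

A *rhombus of type 3* consists of edges
$$e_1=(x,y',*),\quad e_2=(x,y,z),\quad e_3=(x',y',z),\quad e_4=(x',y,*).$$
Its *ends* are $e_1,e_4$ and its *middles* are $e_2,e_3$. Types 1 and 2 are obtained by cyclically shifting the parts. Every rhombus of type $a$ satisfies
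$$w^a(e_1)-w^a(e_4)=\phi(e_2)-\phi(e_3).\tag{1}$$

**Lemma 5.** In a linear tripartite system, every (7,4)-configuration is a rhombus.

*Proof.* Three edges through one vertex already span seven vertices, and a fourth edge on these would violate linearity. So all degrees are at most 2, and each part contains at least two vertices of the configuration. Two parts then contain exactly two, and the edges use all four pairs between them. In the third part two edges share a vertex. By linearity these two edges are otherwise disjoint. ∎

*Proof of Proposition 4.* Let $q\ge5$ be prime and let $G=\mathbb Z_q\times A_1\times A_2\times A_3$, where each $A_a$ is the group of functions $\mathbb Z_q\to\mathbb Z_2$. A bar denotes the $\mathbb Z_q$-component. Let $\bar\phi=0$, and let the $A_a$-component of $\phi(e)$ be the indicator of
$$\{c:\ \bar w^a-c\in\{1,\dots,(q-1)/2\}\}.$$
Keep $e$ if, for each $a$, the $A_a$-component of $w^a$ vanishes at $\bar w^a$. This keeps $|G|^2/8$ edges. Two vertices of an edge determine $\phi$ and hence the third vertex, so the system is linear.

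In a rhombus of type 3, the value of $\bar w^3$ is some $c$ at both ends and $c\pm t$ at the middles, where $t=\bar x-\bar x'$. Evaluating the $A_3$-component of (1) at $c$ gives $t=0$. The rhombus is determined by $z,x,x'$, so there are at most $3|G|^3/q$ rhombi of all types. Since $|G|=q8^q$, the result follows. ∎

We now make this mechanism general and more economical. A *test* consists of:

- a type $a$;
- a *message* $\chi:E\to\mathcal X$;
- an *address* $\alpha:E\to\mathcal A$;
- a kernel $K:\mathcal X\times\mathcal A\to\mathbb R$.

We say that $\phi$ *implements* the test if there are homomorphisms $\gamma_c:G\to\mathbb T$ with
$$\|\gamma_c(\phi(e))-K(\chi(e),c)\|\le\varepsilon\qquad\text{for all }e\in E,\ c\in\mathcal A.$$
To *impose* the test, keep only the edges for which $\gamma_{\alpha(e)}(w^a(e))$ lies in a fixed arc of length $\varepsilon$. Some arc keeps at least an $\varepsilon$-fraction of the edges. Applying $\gamma_c$ to (1) gives the following.

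**Lemma 6.** After the test is imposed, every rhombus of type $a$ whose ends have the same address $c$ satisfies
$$\|K(\chi(e_2),c)-K(\chi(e_3),c)\|\le3\varepsilon.$$

A *label* $\lambda$ is a tuple of kernels with values in $\{0,\pm1\}$. To test a label, test each of its kernels divided by 5. Lemma 6 then gives $\lambda(\chi(e_2),c)=\lambda(\chi(e_3),c)$. An *order test* uses one integer as both message and address, with label $\operatorname{sign}(\xi-c)$.

Let $\nu$ be the norm on kernels whose unit ball is the convex hull of the products $f(\xi)g(c)$ of $\pm1$-valued functions. We use four facts.

- The norm $\nu$ is submultiplicative under pointwise products, and $\nu(f(\xi)g(c))\le\max|f|\max|g|$.
- Consequently, a kernel bounded by $B$ that depends on $c$ only through a function with $P$ values has $\nu\le PB$.
- An equality kernel $1[f(\xi)=g(c)]$ has $\nu\le1$. Indeed, it equals $\mathbb E\,\sigma_{f(\xi)}\sigma_{g(c)}$ for independent random signs $\sigma_i$.
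- Suppose $\xi$ and $c$ each determine a list, $K=K_j$ when the lists first differ in place $j$, and $K=0$ when they agree. Then $\nu(K)\le2\sum_j\nu(K_j)$, because the indicator of a first difference at $j$ is a difference of two equality kernels. In particular, comparing two $b$-bit integers has $\nu=O(b)$.

**Lemma 7.** Suppose $\nu(K)\le\nu_0$ and $|\mathcal X|,|\mathcal A|\le2^\beta$, where $\nu_0,\beta\ge1$. There is $d=\Theta(\nu_0^2\beta)$ such that, for any $q_1,\dots,q_d\ge d/\varepsilon$, the test can be implemented in $\prod_i\mathbb Z_{q_i}$ by a function of the message.

*Proof.* Write $K=\nu_0\,\mathbb E[f(\xi)g(c)]$ and take $d$ independent samples $(f_i,g_i)$. By Hoeffding's inequality and a union bound, some choice satisfies
$$\Big|K(\xi,c)-\frac{\nu_0}{d}\sum_if_i(\xi)g_i(c)\Big|\le\varepsilon/2\quad\text{for all }\xi,c.$$
Let the $i$th coordinate of $\phi$ be the integer nearest to $q_i\nu_0f_i(\xi)/d$, and put $\gamma_c(v)=\sum_ig_i(c)v_i/q_i$. The total rounding error is at most $\varepsilon/2$. ∎

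Several tests are implemented simultaneously by giving them disjoint sets of cyclic factors in a quotient of $G$ and lifting to $G$.

## 3. Proof of Theorem 1

**The tests.** Let $b$ be large and let $G=\mathbb Z_Q^m$, where $m\ge b$ and $4\mid Q$ are chosen below. Represent residues by integers in $[0,Q)$. The *quarter* of $t$ is $\lfloor4t/Q\rfloor$. Split the coordinates into $T=\lceil m/b\rceil$ blocks of size at most $b$.

For each block and each type $a$, define a label as follows.

- The message lists the quarters of $w^1,w^2,w^3$ on the block.
- The address lists the quarters of $w^a$ on the block.
- If the quarters of $w^a$ in the message agree with the address, the label is empty.
- Otherwise the label records the first coordinate $j$ of disagreement, together with the three quarters of the message at $j$.

The label has $s=O(\log b)$ bits, each with $\nu=O(b)$. By Lemma 7, each bit needs $d=\Theta(b^3)$ cyclic factors.

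**The parameters.** Let $Q_0$ be the product of the first $r$ primes exceeding $d/\varepsilon$, where $r=\Theta(b^2\log b)$ and $r\ge6sd/b$. Put $Q=4Q_0^2$, so that $\log Q=\Theta(b^2\log^2b)$.

The quotient $\mathbb Z_{Q_0}^m$ has $mr\ge3Tsd$ cyclic factors of sufficiently large order. So all the tests are implemented by a map $\phi$ with entries in $[0,Q_0)$ that depends only on the quarters of $w^1,w^2,w^3$.

Choose $b$ with $b^5\log^3b=\Theta(\log n)$, and let $m$ be maximal with $3Q^m\le n$. Then $m=\Theta(b^3\log b)$.

**The edges.** First keep those $e$ for which every coordinate of every $w^a$ is at distance more than $2mQ_0$ from the multiples of $Q/4$. We call this the *margin condition*. It fails with probability $O(m^2/Q_0)=o(1)$.

Next fix the three values $|w^a|^2$ by pigeonhole, and impose all the tests. The number of remaining edges is at least
$$\tfrac12Q^{2m}(mQ^2)^{-3}\varepsilon^{3Ts}=n^2\exp\big(-O(b^2\log^2b)\big).$$
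Since $b^2\log^2b=O((\log n)^{2/5}(\log\log n)^{4/5})$, this is the required number.

**Linearity.** If two edges share two vertices, their third vertices differ by a difference of two values of $\phi$. By the margin condition the edges have the same quarters. They therefore have the same $\phi$ and are equal.

**No rhombi.** By symmetry, consider a rhombus of type 3. Put $w_i=w^3(e_i)$ and $\delta=\phi(e_2)-\phi(e_3)$, viewed as integer vectors. By (1) and the margin condition, $w_1-w_4=\delta$ and the ends have the same addresses. So the middles have the same labels.

Suppose one of these labels names a coordinate $j$. Then $w_{2,j}$ and $w_{3,j}$ lie in a common quarter $I$, while $w_{1,j}\notin I$. The quarters of $w^1_j$ also agree at the two middles, so $y_j-y_j'\equiv t\pmod Q$ for some $|t|<Q/4$. We have
$$w_{1,j}\equiv w_{2,j}+t,\qquad w_{4,j}\equiv w_{3,j}-t.$$
Hence $\delta_j\equiv w_{2,j}-w_{3,j}+2t$. The two sides differ by less than $Q$, so they are equal. By the margin condition,
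$$w_{2,j}+t=\tfrac12(w_{2,j}+w_{3,j}+\delta_j)\in I,$$
a contradiction.

Thus $w_1,\dots,w_4$ have the same quarters in every coordinate. The congruence $w_2+w_3\equiv w_1+w_4$ is then an equality of integer vectors. All four vectors have the same norm, so the parallelogram law gives $|w_2-w_3|=|\delta|$. It follows that
$$|w_1-w_2|,\ |w_1-w_3|\le|\delta|\le mQ_0.$$
These two vectors represent $y-y'$ and $x-x'$. By the margin condition, $e_2$ and $e_3$ have the same quarters for all three types, so $\delta=0$. The displayed inequality now gives $e_2=e_3$.

By Lemma 5, the system is (7,4)-free. ∎

## 4. Proof of Theorem 2

We can now afford only boundedly many tests. The difficulty is that a test needs coordinates in which to store $\phi$, and configurations inside those coordinates must also be excluded.

Let $m$ be a large power of 5 and put $M=m^{10}$. We take
$$G=U\times V,\qquad U=\mathbb Z_N,\qquad V=\mathbb Z_Q^M,$$
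and denote components by subscripts. There are three families of tests.

- **Family A** reads $V$ coarsely and is implemented in $U$.
- **Family B** reads a compressed description of $U$ and is implemented in the first half of the coordinates of $V$.
- **Family C** reads two convex functions on $V$ and is implemented in the second half of $V$. It perturbs only boundedly many coordinates, chosen so that the perturbation does not spoil its own readings.

Every entry of $\phi_V$ will lie in $[0,M)$. All constants in this section are independent of $m$.

### 4.1 Family A

Put $\eta=M^{-3}$, $\mathbf e(t)=\exp(2\pi it)$ and $\kappa(t)=\cos^{2M^6}(\pi t)$. Then $\kappa(t)\le e^{-9}$ when $\|t\|\ge\eta$. For $\delta\in\mathbb T^M$ let
$$\mu_j(\delta)=(1-\kappa(\delta_j))\prod_{i<j}\kappa(\delta_i).$$
These weights are nonnegative and sum to at most 1.

Let $\theta(t)$ equal 1 for $\|t\|\le\eta$, equal 0 for $\|t\|\ge2\eta$, and be linear in between. For $\delta,\xi\in\mathbb T^M$ define, extending by continuity,
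$$K_1(\delta,\xi)=\sum_j\mu_j(\delta)\frac{\mathbf e(\xi_j)}{|\mathbf e(\delta_j)-1|},\qquad
K_2(\delta,\xi)=\sum_j\mu_j(\delta)\theta(\delta_j)\frac{\|\xi_j\|^2}{2\|\delta_j\|^2}.$$
Both are even in $\delta$. Since $1-\kappa(t)=\sin^2(\pi t)\sum_{0\le i<M^6}\cos^{2i}(\pi t)$, both have size and Lipschitz constant $M^{O(1)}$.

Fix $P\ge M^5$, a constant power of $M$, such that both functions are $(P/M)$-Lipschitz in the supremum metric. Put $Q=P^4$.

Let $\omega^a=w^a_V/Q\in\mathbb T^M$, and let $\hat\omega^a$ be obtained by rounding its coordinates down to multiples of $1/P$. For each type $a$, use message $(\hat\omega^a,\hat\omega^{a+1})$ and address $\hat\omega^a$. The three kernels are $\frac14\operatorname{Re}K_1$, $\frac14\operatorname{Im}K_1$ and $\frac14K_2$, evaluated at $(\hat\omega^a-c,\hat\omega^{a+1})$. We require:

> **(A)** Every coordinate of every $\omega^a$ is at distance at least $1/(PM^2)$ from the multiples of $1/P$, and at least $M^{-2}$ from $1/2$.

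Each product $\prod_{i<j}\kappa(\omega_i-c_i)$ is a convex combination of kernels $\cos2\pi\langle k,\omega-c\rangle$ with $k\in\mathbb Z^M$, so it has $\nu\le2$. The rest of the $j$th summand depends on $c$ only through $c_j$. Hence all these tests have $\nu=M^{O(1)}$.

By Lemma 7 they can be implemented in $\mathbb Z_{N^*}$, where $N^*$ is a product of distinct large primes and $\log N^*=M^{O(1)}$. Thus $\phi_U$ depends only on $\hat\omega^1,\hat\omega^2,\hat\omega^3$.

Given $n$, let $m$ be the largest power of 5 with $3N^*Q^M\le n$. Then take $N=2^kN^*$ maximal with $3NQ^M\le n$. This gives $|G|\ge n/6$ and $\log N\le\log n=M^{O(1)}$.

### 4.2 Family B

Define
$$N_0=N,\qquad X_r=\max(M,N_r^{1/m}),\qquad N_{r+1}=4mX_r^2.$$
Since $\log N=m^{O(1)}$, there is a constant $r_0$ with $N_{r_0}\le M^3$. Put
$$D=2^{r_0},\qquad \ell_0=100D^2,\qquad J=(\ell_0!)^D,$$
and let $R$ be an integer constant that is large in terms of these.

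For each type $a$ we define integers $h_r\in[0,N_r)$. Let $h_0$ represent $w_U^a$. Given $h_r$, take distinct primes $q_1,\dots,q_m\in(X_r,2X_r]$ and independent uniform shifts $\vartheta_j\in\mathbb Z_{q_j}$, the same for all edges. Put
$$\tau_j=\Big\{\frac{h_r+\vartheta_j}{q_j}\Big\},\qquad Y_j=\{J\tau_j\},\qquad h_{r+1}=\sum_{j\le m}(q_jY_j)^2.$$

Use an order test for $h_{r_0}$. For each $r<r_0$, use one further label test, defined from the quantities
$$\Gamma_j=\big(\lfloor Rm^{4(j-i)}Y_i\rfloor\big)_{i\le\min(j,m)}\quad(j\le m+1),\qquad
S_j=\Big\lfloor m^{C_0m}\sum_{i\le j}Y_i^2\Big\rfloor\quad(j\le m),$$
where $C_0=6\cdot2^D$. Note that $\Gamma_{j+1}$ determines $\Gamma_j$.

Both message and address consist of all the $\Gamma_j$, $S_j$ and $\lfloor R\tau_j\rfloor$. This takes $O(m^2\log m)$ bits. Mark the data of the address with primes. The label is empty if $\Gamma_{m+1}=\Gamma_{m+1}'$. Otherwise let $j$ be least with $\Gamma_j\ne\Gamma_j'$. The label records the parity of $j$ and, if $j\le m$, also
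$$\lfloor R\tau_j\rfloor,\qquad\lfloor R\tau_j'\rfloor,\qquad\operatorname{sign}(S_j-S_j').$$

This label has boundedly many bits, each with $\nu=O(m^2\log m)$. By Lemma 7, all of family B needs $O(m^6\log^3m)$ factors $\mathbb Z_M$. These fit in the first half of $V$, and this part of $\phi_V$ depends only on the $w_U^a$. We require:

> **(B)** For all $a$ and $r<r_0$, every number $Rm^{4(j-i)}Y_i$ appearing in some $\Gamma_j$ is at distance at least $m^{-3}$ from the integers.

### 4.3 Family C

Lift $w^1_V,w^2_V$ to integer vectors $W^1,W^2\in(-Q/2,Q/2)^M$, and put $W^3=-W^1-W^2$.

Let $\psi$ be the piecewise linear function that agrees with $t^2/m$ on $m\mathbb Z$. It is even and convex, and it takes integer values on $\mathbb Z$. It satisfies
$$\max(|t|,t^2/m)\le\psi(t)\le t^2/m+m/4,\qquad\psi(km+t)=k^2m+2kt+\psi(t)\quad(k\in\mathbb Z).$$
Define
$$\Psi(W)=\sum_i\psi(W_i),\qquad H(W)=|W|^2.$$
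The function $\Psi-H/m$ is 1-Lipschitz in the $\ell_1$ norm.

Fix constants $t_0$ and $s\equiv1\pmod5$ with $m^{t_0}\ge100MQ^2$ and $m^{6s}\ge Q^2$. Put $\ell=\ell_0+20t_0$. Then choose integer constants $\rho_\Psi\ll\rho_H\ll\rho$, each sufficiently large in terms of all earlier constants.

For $F\in\{\Psi,H\}$ and each type $a$, choose an independent uniform shift $\vartheta_{F,a}\in\{0,\dots,\rho_Fm^{t_0}-1\}$. For $0\le t\le t_0$ put
$$[F^a]_t=\Big\lfloor\frac{F(W^a)+\vartheta_{F,a}}{\rho_Fm^t}\Big\rfloor.$$
For $t<t_0$, the *digit* indexed by $(F,a,t)$ is $[F^a]_t\bmod m\in\{0,\dots,m-1\}$. We require:

> **(C1)** Each of the displayed fractions has fractional part in $[1/4,3/4]$.

Since $0\le F(W^a)\le MQ^2$, the value $[F^a]_{t_0}$ is the same for all edges satisfying (C1).

In the second half of the coordinates choose disjoint blocks $B(F,a,t,c)$ of size $m^8$, one for each digit index and each digit value $c$. Let $I$ be an $s$-subset of a block.

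- Call $I$ *exact* for $e$ if, for $a=1,2$, all $W_i^a$ with $i\in I$ are multiples of $m$ and $\sum_{i\in I}W_i^a=0$. The same then holds for $a=3$.
- Call $I$ *close* for $e$ if, for $a=1,2$, these coordinates are within $\rho$ of $m\mathbb Z$ and $|\sum_{i\in I}W_i^a|\le\rho$.

Let $\mathcal F$ contain each $s$-subset of each block independently with probability $c_0Q^2m^{-6s-2}$, where $c_0$ is a small constant. We require:

> **(C2)** For each digit index $(F,a,t)$, with digit value $c$, exactly one member $I$ of $\mathcal F$ inside $B(F,a,t,c)$ is close for $e$, and this $I$ is exact.

Call these $6t_0$ sets the *tuples* of $e$. On the second half of $V$, let $\phi_V(e)$ be the sum of their indicator vectors. This implements an order test of type $a$ for each digit, using
$$\gamma_c(x)=\frac15\sum_{c'}\operatorname{sign}(c'-c)\sum_{i\in B(F,a,t,c')}x_i.$$

### 4.4 Positive density

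Choose $e\in\Omega$ uniformly, independently of the shifts and of $\mathcal F$. By a union bound, (A) and (B) fail with probability $O(1/m)$.

Because of the shifts, the six residues $F(W^a)+\vartheta_{F,a}\bmod\rho_Fm^{t_0}$ are jointly uniform and independent of $(e,\mathcal F)$. Exposing them from the lowest place upwards shows that (C1) has probability at least $3^{-6(t_0+1)}$.

Condition on these residues. This fixes the blocks in (C2), and the conditions for different blocks are independent.

In one block, a given $I$ is exact with probability $\Theta(m^{-2(s-1)}Q^{-2})$. So the expected number of exact members of $\mathcal F$ is $\Theta(c_0)$. Given the coordinates in $I$, a set $I'$ with $|I'\setminus I|=j\ge1$ is close with probability $O(m^{-2(j-1)}Q^{-2})$, and there are $O(m^{8j})$ such sets. Hence, given that $I\in\mathcal F$ is exact, the expected number of other close members is $O(c_0)$. The block therefore satisfies (C2) with probability $\Omega(c_0)(1-O(c_0))$, which is a positive constant.

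Fix shifts and $\mathcal F$ for which a constant fraction of $\Omega$ satisfies (A), (B), (C1) and (C2). Then make three further restrictions:

1. Confine each of the three values $h_0$ to one half of $[0,N)$.
2. Fix the six values $F(W^a)$ modulo $\rho$.
3. Impose all the tests.

Each costs a constant factor, so $\Omega(n^2)$ edges remain.

### 4.5 Walks

A *walk* is a sequence of edges, not necessarily distinct,
$$e_k=(x_k,y_k,z),\qquad e_k'=(x_{k+1},y_k,z')\qquad(0\le k\le\ell).$$
We prove that $u:=z-z'$ is zero for every walk.

The same proof applies after a cyclic shift of the parts. The only asymmetry is in the lifts $W^a$, and we use only that they sum to zero and that two of them are centred representatives.

This will prove Theorem 2. Two distinct edges sharing two vertices give a periodic walk with $u\ne0$, so the system is linear. For $p,q$ in the same part, a cycle in $\mathcal H_{pq}$ also gives such a walk, as does a path with $2\ell+4$ edges. For $p,q$ in different parts, the components of $\mathcal H_{pq}$ have at most two edges.

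The edge equations give
$$x_{k+1}=x_k+u+\phi(e_k')-\phi(e_k),\qquad y_{k+1}=y_k-u+\phi(e_{k+1})-\phi(e_k').$$
Hence every edge $e$ of the walk satisfies
$$w^a(e)=w^a(e_0)+p^a(e)\,u+\text{error},\tag{2}$$
where the error is a sum of $O(1)$ differences of values of $\phi$ on the walk. The *positions* $p^a$ are:

| | $p^1$ | $p^2$ | $p^3$ |
|---|---|---|---|
| $e_k$ | $-k$ | $-k$ | $2k$ |
| $e_k'$ | $1-k$ | $-k-2$ | $2k+1$ |

The edges $e_k,e_k',e_{k+1},e_{k+1}'$ form a rhombus of type 1. The edges $e_k',e_{k+1},e_{k+1}',e_{k+2}$ form a rhombus of type 2. In either case, for the type $a$ concerned, the ends have a common position $p$ and the middles have positions $p\pm1$.

Suppose a label test of type $a\in\{1,2\}$ has message equal to address, and that on the walk this is a function $\chi_p$ of the position alone. Then Lemma 6 gives
$$\lambda(\chi_{p+1},\chi_p)=\lambda(\chi_{p-1},\chi_p)\tag{3}$$
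for each of these rhombi. For an order test, (3) says that the sequence is either constant or moves strictly up and down alternately.

To *trim* a walk, delete its first two and last two indices $k$ and reindex. We trim at most $4t_0$ times, so at least $\ell_0$ positions always remain.

### 4.6 Step 1: no wrap-around in $V$

Put $\upsilon=u_V/Q$ and $\xi=\omega^2(e_0)$. Consider the rhombi of type 1 with $k=0,1$. By (A), their ends have the same address $c$ for family A. At the middles, up to errors $O(1/P)$, the vector $\hat\omega^1-c$ equals $\pm\upsilon$, and $\hat\omega^2$ equals $\xi-(k+2)\upsilon$ or $\xi-(k+1)\upsilon$. Put
$$\Delta_{i,k}=K_i(\upsilon,\xi-(k+2)\upsilon)-K_i(\upsilon,\xi-(k+1)\upsilon).$$
By Lemma 6 and the Lipschitz bound, the real and imaginary parts of $\Delta_{i,k}/4$ are within $4\varepsilon$ of integers.

Directly from the definitions,
$$\Delta_{1,0}=\sum_j\mu_j(\upsilon)\zeta_j\quad\text{with }|\zeta_j|=1,\qquad
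\Delta_{2,1}-\Delta_{2,0}=\sum_j\mu_j(\upsilon)\theta(\upsilon_j).$$
The second identity uses that $\xi_j$ is at distance at least $M^{-2}>6\eta$ from $1/2$. Both sums have absolute value at most 1, so both have absolute value at most $32\varepsilon$.

Suppose some $\|\upsilon_j\|\ge\eta$, and take the first such $j$. The second sum gives
$$\prod_{i<j}\kappa(\upsilon_i)=1-\sum_{i<j}\mu_i(\upsilon)\ge1-32\varepsilon.$$
Then $\mu_j(\upsilon)>0.9$, so $|\Delta_{1,0}|>0.8$, a contradiction.

Thus $u_V$ has a representative $v\in\mathbb Z^M$ with $\|v\|_\infty<Q/M^3$. By (A), the $V$-component of (2) now holds over the integers:
$$W^a(e)=Z^a(p^a(e))+\text{error},\qquad\text{where } Z^a(p)=W^a(e_0)+pv.$$

### 4.7 Step 2: $\phi_U$ is constant

**Lemma 8.** Let $a\in\{1,2\}$, $F\in\{\Psi,H\}$ and $t<t_0$. Suppose that $[F^a]_{t+1}$ is constant on the walk, and that every edge of the walk satisfies
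$$|F(W^a(e))-F(Z^a(p^a(e)))|<\rho_Fm^t/4.$$
Then $[F^a]_t$ is constant on the edges that survive one trimming. At their positions, the second differences of $F\circ Z^a$ are less than $2\rho_Fm^t$.

*Proof.* By (C1), the value of $[F^a]_t$ at position $p$ is the floor of $(F(Z^a(p))+\vartheta_{F,a})/(\rho_Fm^t)$. The floor of a convex sequence has no strict local maximum. The digit differs from $[F^a]_t$ by a constant, so (3) forces it to be constant at all the surviving positions and their neighbours. There the values of $F\circ Z^a$ lie in one interval of length $\rho_Fm^t$. ∎

The errors in the $V$-component of (2) have $\ell_1$ norm $O(M^2)$, so they change $\Psi$ by $O(M^2Q)$. Apply Lemma 8 with $F=\Psi$ and $a=1$, from $t=t_0-1$ down to the value with $m^t=M^3Q$.

Every second difference of $\Psi\circ Z^1$ is at least $2|v|^2/m-Mm/2$. Hence $|v|=O(M^2P^2)$. This is much smaller than the margin $Q/(PM^2)=P^3/M^2$ in (A).

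So all three $\hat\omega^a$ are constant on the walk, and therefore $\phi_U$ is constant.

### 4.8 Step 3: $u_U=0$

Fix a window of $\ell_0$ consecutive positions of type 1. The $U$-component of (2) now has no error. Since $h_0$ lies in one half of $[0,N)$, it is a linear function of the position.

Write $\operatorname{osc}$ for maximum minus minimum, and call a pair of consecutive positions a *step*. We need two facts about polynomials on windows of at most $\ell_0$ points.

**(P1)** If $f$ has degree at most $d\le2D$, its oscillation on any $d+1$ points is $\Omega(\operatorname{osc}f)$. All but at most $d$ steps change $f$ by $\Omega(\operatorname{osc}f)$.

This follows from Lagrange interpolation, applied to $f$ and to its first difference.

**(P2)** Let $f$ be an $\mathbb R^j$-valued polynomial of degree at most $D$, with $|f|\le1$ on a window of more than $2D$ points. If some coordinate has oscillation $\gamma$, then $\operatorname{osc}|f|^2=\Omega(\gamma^{2^D})$.

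To see this, start the window at 0 and write $f=\sum a_kp^k$, so that $|a_k|=O(1)$. Put $\zeta=\operatorname{osc}|f|^2$. For $k\ge1$, the coefficient of $p^{2k}$ in $|f|^2$ gives $|a_k|^2=O(\zeta+\sum_{k'>k}|a_{k'}|)$. Downward induction gives $|a_k|=O(\zeta^{2^{-(D-k+1)}})$, proving (P2).

**Lemma 9.** Let $r<r_0$. If $h_r$ is a polynomial of degree $d\le D$ on the window, then each corresponding $Y_i$ is a polynomial of degree at most $d$.

*Proof.* If $\lfloor RY_i\rfloor$ is constant, the differences of $Y_i$ of order $d+1$ are integers of absolute value at most $2^{D+1}/R<1$. So $Y_i$ is then such a polynomial. It therefore suffices to show that $\Gamma_m$ is constant.

Suppose not, and let $j\le m$ be least such that $\Gamma_j$ is nonconstant. Then $Y_1,\dots,Y_{j-1}$ are polynomials. Call a step a *$j$-step* if it changes $\Gamma_j$.

The label $\lambda(\chi,\chi')$ determines $\lambda(\chi',\chi)$. So by (3), all steps have the same label when the even endpoint is taken as the address.

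*First, $Y_j$ is congruent modulo 1 to a polynomial $\tilde Y$ of degree at most $D$ and oscillation less than 1.* There are two cases.

- Suppose there are at least $2D+2$ $j$-steps. Their labels agree, so $\lfloor R\tau_j\rfloor$ is the same at $D+1$ even positions. Let $\tilde Y$ be $J$ times the polynomial interpolating $\tau_j$ there. The Lagrange basis polynomials become integer-valued on multiplication by $J$, so $\tilde Y\equiv Y_j\pmod1$.
- Otherwise $\lfloor RY_j\rfloor$ is constant at $D+1$ consecutive positions. Let $\tilde Y$ interpolate $Y_j$ there. The Lagrange basis polynomials for consecutive integers are integer-valued, so again $\tilde Y\equiv Y_j\pmod1$.

In both cases $\operatorname{osc}\tilde Y=O_D(J/R)<1$.

It follows that $\lfloor\tilde Y\rfloor$ changes at most $D$ times. So there is a subwindow of at least $50D$ points on which $Y_1,\dots,Y_j$ are all polynomials.

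*Next, almost all steps of the subwindow are $j$-steps.* Some coordinate $i\le j$ changes its entry in $\Gamma_j$. By (B), its polynomial (namely $\tilde Y$ if $i=j$) has oscillation at least
$$\gamma=m^{-3-4(j-i)}/R.$$
By (P1), all but $D$ steps of the subwindow change $Y_i$ by $\Omega(\gamma)$. This exceeds $m^{-4(j+1-i)}/R$, so these steps change $\Gamma_{j+1}$. Their first difference is at $j$ or $j+1$. All labels have the same parity and at least one $j$-step exists, so they are $j$-steps.

*Finally, we reach a contradiction.* Apply (P1) and (P2) to $(Y_1,\dots,Y_j)/\sqrt m$ on the subwindow. All but $2D$ of its steps change $\sum_{i\le j}Y_i^2$ by more than $m^{-C_0m}$. These steps change $S_j$ strictly, in the same direction. The first difference of this sum changes sign at most $2D$ times.

So there are two consecutive $j$-steps along which $S_j$ is strictly monotone. This contradicts (3). ∎

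By Lemma 9 and induction, $h_r$ has degree at most $2^r$ for every $r\le r_0$. A polynomial of degree at most $D$ cannot move up and down alternately on $\ell_0$ points. So the order test makes $h_{r_0}$ constant.

If $h_{r+1}$ is constant, the vector polynomial $(q_jY_j)_j$ has constant norm and is therefore constant. Then $h_r$ is constant modulo every $q_j$. Since $\prod_jq_j>N_r$, it is constant.

Descending to $r=0$ gives $u_U=0$. In particular, the part of $\phi_V$ belonging to family B is constant on the walk.

### 4.9 Step 4: $v=0$

The errors in (2) are now signed sums of $O(1)$ indicators of tuples of edges of the walk. Call a coordinate *active* if it lies in such a tuple, and let $\beta$ be the maximum of $|v_i|$ over active $i$.

Each tuple $I$ satisfies $\sum_{i\in I}W_i^a=0$ at its own edge. Hence $\sum_{i\in I}Z^a(p)_i=O(1+\beta)$ at every position. For every $a$ and every edge $e$ of the walk, it follows that
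$$\begin{aligned}|H(W^a(e))-H(Z^a(p^a(e)))|&=O(1+\beta),\\ |\Psi(W^a(e))-\Psi(Z^a(p^a(e)))|&=O(1+\beta/m).\end{aligned}\tag{4}$$
The second estimate follows from the first because $\Psi-H/m$ is Lipschitz. The implied constants do not depend on $\rho_\Psi,\rho_H,\rho$.

**The active coordinates of $v$ are bounded.** We show by downward induction on $t$ that, after trimming,
$$[\Psi^1]_t\text{ is constant}\qquad\text{and}\qquad\psi(\beta)\le2\rho_\Psi m^t.$$
This holds for $t=t_0$. If it holds for $t+1$, then $\beta/m\le(2\rho_\Psi m^t)^{1/2}$. Since $\rho_\Psi$ is large, (4) gives the hypothesis of Lemma 8 for $t$.

Let $i$ lie in a tuple of an edge $e$ that survives the trimming. Exactness gives $Z^1(p^1(e))_i=km+\sigma$ with $k\in\mathbb Z$ and $\sigma=O(1)$. The contribution of coordinate $i$ to the second difference at this position is
$$\psi(\sigma+v_i)+\psi(\sigma-v_i)-2\psi(\sigma)\ge2\psi(v_i)-O(1).$$
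All other coordinates contribute nonnegatively. Lemma 8 therefore gives $\psi(v_i)\le\rho_\Psi m^t+O(1)\le2\rho_\Psi m^t$, completing the induction.

At $t=0$ we obtain $\beta\le2\rho_\Psi$.

**All of $v$ is bounded.** By (4), the errors in $H$ are now less than $\rho_H/4$. Apply Lemma 8 with $F=H$ down to $t=0$, for both $a=1$ and $a=2$. This gives $|v|^2<\rho_H$ and
$$\langle W^a(e_0),v\rangle=O(\rho_H)\qquad(a=1,2).$$
The same estimate holds for $a=3$, since the $W^a$ sum to zero.

By (4), each $H(W^a)$ varies by $O(\rho_H)$ along the walk. Each $W^a$ varies by $O(\rho_H)$ in $\ell_1$, so each $\Psi(W^a)$ also varies by $O(\rho_H)$.

**Conclusion.** These six values were fixed modulo $\rho\gg\rho_H$, so they are constant on the walk. All its edges therefore use the same blocks. A tuple that is exact for one edge is close for all the others, so by (C2) all edges have the same tuples.

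Thus $\phi$ is constant and (2) has no error. Now $|W^1(e_0)+pv|^2$ is constant in $p$, which forces $v=0$. Hence $u=0$. ∎

## 5. Proof of Theorem 3

Let $m$ be large and even, and let $B(r)$ be the ball of radius $r$ about the origin in $\mathbb R^m$. Put
$$\sigma=m^{-4},\qquad T=m^{m-3},\qquad N=m^{4m-4}.$$
Make the following independent random choices.

- Take $T$ uniformly random skew-symmetric orthogonal matrices $J_i$, and put $P_i=J_i+I/m$.
- Take $N$ left vertices $x$ uniformly from $B(1)$.
- Take $N$ right vertices $y$ uniformly from $B(1+2/m)$.
- Take $N$ colours $(i,d)$, with *index* $i$ uniform in $[T]$ and $d$ uniform in $B(1/m)$.

Note that $\langle v,P_iv\rangle=|v|^2/m$ and $|P_iv|=(1+m^{-2})^{1/2}|v|$.

Call $(x,y,(i,d))$ a *candidate* if $|y-P_ix-d|\le\sigma$. Given everything except $y$, this has probability $p=\sigma^m(1+2/m)^{-m}$. Call a candidate *good* if:

1. $|x|\ge1-1/m$;
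2. $|y-P_jx|>1/m+2/m^2$ for every $j\ne i$;
3. no other colour of index $i$ forms a candidate with $x,y$;
4. every other candidate $(x',y')$ of the same colour satisfies $\langle P_i(x-x'),y-y'\rangle>m^{-9}$.

**Most candidates are good.** Condition on a given triple being a candidate. Condition 1 fails with probability at most $1/e$.

For $j\ne i$, the vector $J_jx$ is uniform on an $(m-2)$-dimensional sphere of radius $|x|$. A ball of radius $r<|x|$ covers at most an $(r/|x|)^{m-2}$ fraction of this sphere. So, given condition 1, condition 2 fails with probability $O(Tm^{-(m-2)})=O(1/m)$.

Condition 3 fails with probability at most $N(\sigma m)^m/T=1/m$.

For condition 4, the expected number of other candidates of the same colour through $x$ or $y$ is at most $2N\sigma^m=o(1)$. For the remaining candidates, put
$$\xi=y-P_ix-d,\qquad\xi'=y'-P_ix'-d,\qquad h=P_i(x-x').$$
A violation implies $|h+(\xi-\xi')/2|^2\le\sigma^2(1+1/m)$. Given that $(x',y')$ is a candidate, $x'$ is uniform and independent of $\xi'$, so this has probability at most $2\sigma^m$. The expected number of violations is at most $2N^2p\sigma^m=o(1)$.

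Hence some outcome has $\Omega(N^3p)=\Omega(N^2m^{-4})$ good candidates.

**The graph.** Keep the good candidates for which $\langle x,y\rangle$ lies in a suitable interval of length $m^{-6}$ and $|y-P_ix|^2$ lies in a suitable interval of length $m^{-9}$. Since $|y-P_ix|^2\le4m^{-2}$, we can keep $\Omega(N^2m^{-17})$ of them.

Regard them as coloured edges $xy$. By conditions 2 and 3, each pair receives at most one colour. By condition 4, the colouring is proper.

**Every 4-cycle is rainbow.** Suppose $xy$ and $x'y'$ have the same colour $(i,d)$, and that $xy'$ and $x'y$ are edges. Put $v=x-x'$. The first interval gives
$$2m^{-6}\ge\langle v,y-y'\rangle\ge|v|^2/m-2\sigma|v|,$$
so $|v|\le m^{-2}$.

If $xy'$ or $x'y$ has index $j$, the triangle inequality now gives $|y-P_jx|\le1/m+2/m^2$. By condition 2, all four edges have index $i$. The second interval then gives
$$2\langle P_iv,y-y'\rangle=|y'-P_ix|^2+|y-P_ix'|^2-|y-P_ix|^2-|y'-P_ix'|^2\le2m^{-9}.$$
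This contradicts condition 4.

Finally, take the largest even $m$ with $2N\le n$. Then $N=\Omega(nm^{-8})$ and $m=o(\log n)$. The graph has $\Omega(n^2m^{-33})\ge n^2/(\log n)^{33}$ edges. ∎
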